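\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{fullpage}

\newcounter{thm} \numberwithin{thm}{section}
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}
\baselineskip=17pt

\title{Additive Correlation in Dense Sets of Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $A\subset[1,N]$ be a set of integers with $|A|\geq N^{1-c}$, where $c>0$ is a small absolute constant. We prove that
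\[x_1^3+x_2^3+x_3^3=y_1^3+y_2^3+y_3^3\]
has at least $|A|^6N^{-4-o(1)}$ non-trivial solutions in $A$. In particular, a $B_3$ subset of the first $N$ cubes has $O(N^{1-c})$ elements. The main tool is an inverse theorem, with polynomial bounds, for moving systems of linear forms of any complexity.
\end{abstract}
\maketitle

\section{Introduction}
A set of integers is a $B_k$ set if its sums of $k$ elements are distinct up to reordering; the $B_2$ sets are the Sidon sets. A $B_k$ set in $[1,M]$ has $O(M^{1/k})$ elements, and the number of $k$-th powers up to $M$ is of the same order. The powers, however, miss many residue classes, and one expects this to be incompatible with having distinct sums.

Hanson \cite{H} made this precise for $k=2$ in his work on the inverse problem for the large sieve. He showed that a large set occupying half of the classes modulo each prime correlates additively with the squares, and so saved a power of a logarithm in the size of such a set when it is Sidon. The case of subsets of the squares goes back to Alon and Erd\H os \cite{AE}. Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY} proved that a Sidon subset of the first $N$ squares and a $B_3$ subset of the first $N$ cubes have, respectively, size
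\begin{equation}\label{Old}
\ll N\exp\left(-c\frac{\log N}{\log\log N}\right)\quad\text{and}\quad\ll N\exp\left(-c\frac{\sqrt{\log N}}{\log\log N}\right).
\end{equation}
Related results appear in \cite{CMPY,HMP}. For squares, a power saving is announced in \cite[Remark 1.1]{D}. For cubes, (\ref{Old}) is the best bound known to us.

We study the system
\begin{equation}\label{Segre}
x_1+x_2+x_3=y_1+y_2+y_3,\qquad x_1^3+x_2^3+x_3^3=y_1^3+y_2^3+y_3^3,
\end{equation}
which defines the Segre cubic. A solution is trivial if $x$ is a permutation of $y$. Our main result is this.

\begin{Theorem}\label{MainTheorem}
There is an absolute constant $c>0$ such that, for large $N$, every set of integers $A\subset[1,N]$ with $|A|\geq N^{1-c}$ contains at least $|A|^6N^{-4-o(1)}$ non-trivial solutions of (\ref{Segre}).
\end{Theorem}

Some comments are in order. Firstly, the count is optimal up to the factor $N^{o(1)}$. Vaughan and Wooley \cite{VW} showed that $[1,N]$ contains $\asymp N^2(\log N)^5$ non-trivial solutions, so a random set has no more than the stated number.

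Secondly, the bounds (\ref{Old}) come from using congruences to force the additive energy above its diagonal contribution. The solutions in Theorem \ref{MainTheorem} are far fewer than the trivial ones, so we have to count them separately.

Finally, we count them along the lines which cover the Segre cubic. On one line we have six linear forms in two variables. Such a system is governed by nilsequences, and the inverse theorem of \cite{LSS} for these is only quasipolynomial. The next theorem says that when the line moves, only polynomial phases survive, and the bounds become polynomial.

Let $L_1,\ldots,L_m\in\ZZ[w,z]$, with $m\geq3$, be linear forms in $z\in\ZZ^2$ whose coefficients are forms of degree $d$ in $w\in\ZZ^n$. We call this a \emph{moving system} if
\begin{enumerate}[(i)]
\item the two coefficients of each $L_j$ are coprime in $\QQ[w]$, and no determinant $\det(L_i,L_j)$ with $i\ne j$ vanishes identically;
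\item for all $a,b\geq1$, the $m$ polynomials $L_j(w,z)^aL_j(w',z')^b$ are linearly independent.
\end{enumerate}
Put $R=N^\eta$ and $U=N/R^d$. Let $\omega:\ZZ^n\to[0,1]$ be supported on points $|w|\ll R$ at which $\max_j|L_j(w,z)|\gg R^d|z|$ for all $z$. For functions supported on $|x|\ll N$, set
\[\Lambda(f_1,\ldots,f_m)=\frac1{R^nU^2}\sum_{w,z}\omega(w)\prod_{j=1}^mf_j(L_j(w,z)).\]

\begin{Theorem}\label{Inverse}
Fix a moving system and a sufficiently small $\eta>0$. There are $s$ and $C$ such that the following holds for all small $c>0$ and all $N\geq N_0(c)$. If all $|f_j|\leq1$ and $|\Lambda(f_1,\ldots,f_m)|\geq N^{-c}$, then for each $j$ there is a real polynomial $P$ of degree at most $s$ with
\[\Big|\sum_xf_j(x)e(P(x))\Big|\geq N^{1-Cc}.\]
\end{Theorem}

Here $e(t)=e^{2\pi it}$. Theorem \ref{MainTheorem} gives the power saving for cubes, and for the values of any cubic.

\begin{Corollary}
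Let $q\in\ZZ[x]$ be a cubic. A $B_3$ subset of $\{q(1),\ldots,q(N)\}$ has size $\ll_qN^{1-c}$, with $c>0$ absolute.
\end{Corollary}
\begin{proof}
Completing the cube gives $q(n)=\alpha x^3+\beta x+\gamma$, where $x=an+b$ with integers $a\geq1$ and $b$. Discard $O_q(1)$ values of $n$, so that $x>0$ and $q$ is injective. A non-trivial solution of (\ref{Segre}) then violates the $B_3$ property.
\end{proof}

We have not computed $c$. The proof uses the geometry of (\ref{Segre}), so it does not give a power saving for general ill-distributed sets, nor does it settle the inverse conjecture for the large sieve.

\section{Lemmas and Proofs}
Put $K=N^c$. We write $X\lesssim Y$, or $X=\tO(Y)$, when $|X|\leq K^{O(1)}Y$. Implied constants may depend on the system and on $\eta$, but not on $c$, which is chosen last. A function is \emph{bounded} if it is $\lesssim1$, and a set is \emph{dense} if its relative density is $\gtrsim1$. Classes defined by $\lesssim$ are always used with uniform constants, and are closed under boundedly many operations once the constants are enlarged. We write $[X]$ for an interval $|x|\ll X$ of integers, and $\TT=\RR/\ZZ$.

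Two consequences of the pigeonhole principle will be used often. Let $B\subset[X]$ be dense. Then $\lesssim1$ translates of $B-B$ cover $[X']$ for any $X'\lesssim X$ (\emph{covering}). If $|y|\leq X/K^C$ with $C$ large, then $B\cap(B-\kappa y)$ is dense for some $1\leq\kappa\lesssim1$ (\emph{recurrence}). Also, when projecting a dense set we discard the unpopular fibres, so that dense subsets of the image have dense preimages.

Consider a box whose sides $X_i$ exceed a fixed power of $N$. A real polynomial $P=\sum c_Ix^I$ of bounded degree is \emph{major} on it if $\|qc_I\|\lesssim X^{-I}$ for all $I\neq0$ and some $1\leq q\lesssim1$.

\begin{Lemma}\label{Standard}
\begin{enumerate}[(a)]
\item Let $F,G$ be fixed non-zero coprime integer polynomials, let $w$ be uniform in $[R]^n$, and let $T\leq R$ and $q\geq T$. For some $\theta>0$, each of the events $|F|\leq R^{\deg F}/T$, $q\mid F$ and $\gcd(F,G)>T$ has probability at most $N^{o(1)}T^{-\theta}$.
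\item If $e(P)$ has average $\gtrsim1$ in modulus on a dense convex subset of the box, then $P$ is major.
\item If $\|P\|\leq\eps$ on a dense subset, where $\eps\leq K^{-C}$ with $C$ large, then $\|qc_I\|\lesssim\eps X^{-I}$ for all $I\ne0$ and some $1\leq q\lesssim1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
These facts are standard. In (a), the second bound is the usual count of roots modulo $q$ if $q\leq\sqrt R$. A larger $q$ has a divisor in $[R^{1/4},R^{1/2}]$ or a prime factor above $R^{1/4}$. For the third bound, change variables so that $F$ has constant leading coefficient in $w_1$, and apply the second to each divisor of the resultant in $w_1$. For (b) and (c), see \cite[Sections 3--4]{GT} and \cite[Section 1.1]{T}. In several variables, (c) follows from its linear case after applying (b) to a dense set of the multiples $nP$, $n\leq1/\eps$.
\end{proof}

For a lattice $X$, let $X_N$ be its points of norm at most $N$, and put $\EE_{x\in X}=|X_N|^{-1}\sum_{x\in X}$. Our lattices all have bases of length at most $\sqrt N$, and the variable $z$ is given the norm $R^d|z|$. Norms $\|f\|_p$ and Fourier coefficients are normalized by $\EE$. We put $\|f\|_\poly=\sup_{\deg P\leq s}|\EE f e(P)|$. With $\Delta_hF(y)=F(y)\overline{F(y+h)}$, the box norm along sublattices $H_i$ of $Y$ is given by
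\[\|F\|_{H_1,\ldots,H_k}^{2^k}=\EE_{y\in Y}\EE_{h_1\in H_1}\cdots\EE_{h_k\in H_k}\Delta_{h_1}\cdots\Delta_{h_k}F(y).\]
When all $H_i=Y$ this is the $U^k$ norm. Complex conjugation is denoted by $\mathcal C$.

\begin{Lemma}\label{CS}
Let $\pi:X\to Y$ be a linear map of norm $\lesssim1$ whose fibres in $X_N$ have size $\lesssim|X_N|/|Y_N|$. Let $H_1,\ldots,H_k$, with $k\geq2$, be sublattices of $X$ on which $|\pi t|\gtrsim|t|$. Suppose that $F$ and $b_i$ are bounded, that $b_i$ is $H_i$-invariant, and that $F$ and $(F\circ\pi)\prod b_i$ are supported in balls of radius $O(N)$. If $|\EE_X(F\circ\pi)\prod b_i|\gtrsim1$, then $\|F\|_{\pi H_1,\ldots,\pi H_k}\gtrsim1$.
\end{Lemma}
\begin{proof}
Translate $x$ by $t_1+\cdots+t_k$ and average over $t_i\in(H_i)_N$. As $b_i$ does not depend on $t_i$, applying Cauchy--Schwarz $k$ times removes all the $b_i$. The remaining average is non-negative for each $x$, so we may replace $\pi x$ by $y\in Y$. This gives the box norm with $h_i$ weighted by the autocorrelation of $\pi((H_i)_N)$. For fixed $h_i$ the sum over the other variables is non-negative, so the weights can be removed one at a time.
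\end{proof}

The next lemma is a concatenation result of the type proved in \cite{PP,KKL}, and we follow their method. Write $m^{(t)}$ for $t$ copies of $m\ZZ$.

\begin{Lemma}\label{Concat}
Let $m(w)$ be a fixed non-zero integer polynomial, and let $f$ be bounded and supported on $[N]$. If $\|f\|_{m(w)^{(t)}}\gtrsim1$ for a dense set of $w\in[R]^n$, then $\|f\|_{U^s}\gtrsim1$ for some $s=s(t)$.
\end{Lemma}
\begin{proof}
We have $\|f\|^{2^t}_{m^{(t)}}=\EE fD_m$, where
\[D_m(x)=\EE_{y-x\in m\ZZ}\overline{f(y)}\,\EE_{h\in(m\ZZ)^{t-1}}\prod_{\epsilon\in\{0,1\}^{t-1}\setminus0}\mathcal C^{|\epsilon|}\big(f(x+\epsilon\cdot h)\overline{f(y+\epsilon\cdot h)}\big).\]
By Cauchy--Schwarz, $D_m$ and $D_{m'}$ have correlation $\gtrsim1$ on $[N]$ for a dense set of pairs $w,w'$. By Lemma \ref{Standard} we may assume $g=\gcd(m,m')\lesssim1$. If $t=1$, this gives $1\lesssim\|f\|_{g\ZZ}\lesssim\|f\|_{U^2}$.

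If $t>1$, apply Lemma \ref{CS} with $\pi=(y,y')$. The $H_i$ shift $x,y,y'$ together, and shift one coordinate of $h$ or $h'$ by the opposite amount. We get $\|f\|_{g\ZZ,m^{(t-1)},m'^{(t-1)}}\gtrsim1$, and positivity lets us replace $g\ZZ$ by $\ZZ$. Now fix $w'$ and apply the case $t-1$ to the derivatives of $f$ in the directions not involving $m$. Then do the same with $m'$. Thus $s(t)=2s(t-1)+1$ works.
\end{proof}

\begin{Lemma}\label{Divide}
Let $X,Y\leq N$ exceed a fixed power of $N$, and let $\tau\leq N^{-1/2}$. Suppose that $\TT$-valued functions satisfy $q\psi(x)=\alpha(q)x+\beta(q)+\tO(\tau)$ on a dense set $S\subset[Y]\times[X]$. Then $\psi(x)=\alpha x+\beta+\tO(\tau/Y)$ on a dense subset of $S$, for some constants $\alpha,\beta$.
\end{Lemma}
\begin{proof}
Choose $1=y_0\mid y_1\mid\cdots\mid y_J\asymp Y/K^C$ with ratios at most $N^{1/4}$ and $J\ll1$. Using recurrence in $q$ once for each $y_i$, we find $\kappa\lesssim1$ and a dense set of $x$ on which every $\kappa y_i\psi$ is affine up to $\tO(\tau)$.

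Suppose $\kappa\psi$ is affine up to an error $E(x)\lesssim\tau/y_i$. Then $y_{i+1}E\lesssim N^{1/4}\tau$ is congruent modulo $1$ to an affine function, up to $\tO(\tau)$. By Lemma \ref{Standard}(c), on a suitable residue class of modulus $\lesssim1$ this affine function lifts to a small real one. The congruence is then an equality of real numbers, and we divide it by $y_{i+1}$. After $J$ steps, divide by $\kappa$ using the pigeonhole principle.
\end{proof}

We now set up a calculus of approximately multilinear maps, in the spirit of \cite{GM,M1}. Fix a prime $N\leq N'\lesssim N$. Consider functions $\psi:(\ZZ/N'\ZZ)^j\to\TT$, also viewed on $\ZZ^j$, and write $\psi_y=\psi(\cdot,y)$ for the section in the last variable. Put $\cN_0=\{0\}$ and $\cQ_0=\TT$. Call a function \emph{$\sigma$-tame} if its values lie in $\lesssim1$ arcs of length $\sigma$. We say that
\begin{itemize}
\item $\psi\in\cN_j$ if the $\psi_y$ lie in $\lesssim1$ translates of $\cN_{j-1}$;
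\item $\psi\in\cQ_j$ if all $\psi_y\in\cQ_{j-1}$, and the $\psi_{y+y'}-\psi_y-\psi_{y'}$ lie in $\lesssim1$ translates of $\cN_{j-1}$;
\item $\psi\in\cL_1(X_1;\sigma)$ if $\psi(x)-\alpha x$ is $\sigma$-tame on $[X_1]$ for some $\alpha$;
\item $\psi\in\cL_j(X_1,\ldots,X_j;\sigma)$ if the $\psi_y$ with $y\in[X_j]$ lie in $\lesssim1$ translates of the class $\cL_{j-1}(X_1,\ldots,X_{j-1};\sigma)$.
\end{itemize}
By induction, $\cN_j\subset\cL_j$, and $\cN_j$ and $\cQ_j$ are preserved by integer multiples and by substitutions $x_i\mapsto ax_i+b$. If $\psi\in\cQ_j$, then modulo $\cN_j$ the function $\psi(\ldots,ax_i+b,\ldots)$ is independent of $b$ and additive in $a$.

\begin{Lemma}\label{Extend}
Let $\psi\in\cQ_j$. If $\psi$ vanishes on a dense set, then $\psi\in\cN_j$. If
\[\psi(x)=\alpha(x_2,\ldots,x_j)x_1+\beta(x_2,\ldots,x_j)+\tO(\sigma)\]
on a dense subset of $\prod[X_i]$, then $\psi\in\cL_j(X_1,\ldots,X_j;\sigma)$.
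\end{Lemma}
\begin{proof}
By induction, $\psi_y$ lies in $\cN_{j-1}$, or in $\cL_{j-1}$, for $y$ in a dense set $B$. By covering, every $y$ is $t+b-b'$ with $b,b'\in B$ and $\lesssim1$ choices of $t$. The functions $\psi_y-\psi_t-\psi_b+\psi_{b'}$ lie in $\lesssim1$ translates of $\cN_{j-1}$. For $\cL_1$, argue in the same way with $\psi(x)-\alpha x$.
\end{proof}

\begin{Lemma}\label{BSG}
Let $g$ be bounded and supported on $[N]$, with $N'/N$ large. Let $\phi$ take values in $\frac1{N'}\ZZ/\ZZ$, and suppose that $\Delta_{h_1}\cdots\Delta_{h_j}g$ has a Fourier coefficient $\gtrsim1$ at $\phi(h)$ for all $h$ in a dense set $H\subset[N]^j$. Then $\phi$ agrees with an element of $\cQ_j$ on a dense subset of $H$.
\end{Lemma}
\begin{proof}
By induction, for a dense set of $y$ there is $\theta(y)\in\cQ_{j-1}$ agreeing with $\phi_y$ on a dense set. By \cite[Proposition 6.1]{G}, any dense subset of an axis-parallel line in $H$ contains $\gtrsim N^3$ additive quadruples respected by $\phi$. Averaging and using Lemma \ref{Extend}, we find $\gtrsim N^3$ additive quadruples respected by $\theta$ modulo $\cN_{j-1}$. We now run the Balog--Szemer\'edi--Gowers argument modulo $\cN_{j-1}$.

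Call $(a,b)$ and $(a',b')$ equivalent if $a-b=a'-b'$ and $\theta(a)-\theta(b)\equiv\theta(a')-\theta(b')$. The pairs equivalent to $\gtrsim N$ others form a dense graph. By \cite[Corollary 6.20]{TV} there are dense sets $A,B$ such that each $(a,b)\in A\times B$ is joined by $\gtrsim N^2$ paths of length three. Given $a,a'\in A$, join them through any $b\in B$ and replace each edge by an equivalent pair. This gives $\gtrsim N^{11}$ twelve-tuples with signed sum $a-a'$, over which the signed sum of $\theta$ is $\equiv\theta(a)-\theta(a')$. There are only $N'^{11}$ tuples with this sum. By considering a maximal family of incongruent values, we see that for each value of $a-a'$ the differences $\theta(a)-\theta(a')$ lie in $\lesssim1$ translates of $\cN_{j-1}$.

It follows that at least half of the pairs in $A^2$ are popular, meaning equivalent to $\gtrsim N$ pairs in $A^2$. Take $r=O(1)$ popular pairs with total difference $t$, and replace them by equivalent pairs $(a_i,a_i')$. The sum of their $\theta$-differences is $\equiv\sum_i(\theta(a_i)-\theta(a'_{i+1}))$, with indices modulo $r$. The vector $(a_i-a'_{i+1})_i$ takes $\gtrsim N^{r-1}$ of its $N'^{r-1}$ possible values, and each value allows $\lesssim1$ translates. So for each $t$ these sums also lie in $\lesssim1$ translates.

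Fix $a_0$ such that $(a,a_0)$ is popular for all $a$ in a dense set $A'\ni a_0$. Write each $y$ as $t+a-a'$ with $a,a'\in A'$ and $\lesssim1$ choices of $t$, taking $t=a'=a_0$ when $y\in A'$. Then $\psi_y=\theta(a_0)+\theta(a)-\theta(a')$ defines the required $\psi\in\cQ_j$.
\end{proof}

Let $k\geq2$. For an integer $q$, let $\iota_a(q)$ act on $\cQ_{k-1}$ by $x_a\mapsto qx_a$ if $a<k$, and let $\iota_k(q)$ be multiplication by $q$. These operators commute, are multiplicative in $q$, and are additive in $q$ modulo $\cN_{k-1}$. Consider an expression which is homogeneous of degree $d_a$ in operators $\iota_a(q)$ with $q\in[R]$, for each $a$. We say it is $\equiv0$ if it lies in
\[\cL_{k-1}(N/R^{d_1},\ldots,N/R^{d_{k-1}};R^{d_k}/N).\]
Such relations may be multiplied by any $\iota_a(q)$. The degrees which occur depend only on the system, so we may take $\eta$ small enough that all $R^{d_a+3}\leq\sqrt N$. The next lemma is the step which excludes nilsequences.

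\begin{Lemma}\label{Cancel}
Let $\psi,\beta\in\cQ_{k-1}$ be expressions of compatible degrees. Suppose that for a dense set of $q\in[R]$ we have $\iota_a(q)\psi\equiv0$, or that for a dense set of $q\in[R]$ we have $\iota_1(q)\psi-\iota_k(q)\beta\equiv0$. Then $\psi\equiv0$.
\end{Lemma}
\begin{proof}
Suppose first that $k>2$ and the last variable is not dilated. For each $q$, a dense set of pairs of sections have their difference in $\cL_{k-2}$. So for a dense set of pairs $y,y'$, the hypothesis holds for $\psi_y-\psi_{y'}$ and $\beta_y-\beta_{y'}$. We conclude by induction and covering. If $k>2$ and the last variable is dilated, take two values $q,q'\gtrsim R$ with $\gcd(q,q')\lesssim1$. The numbers $qy+q'y'$ form a dense set, and covering again applies.

This leaves functions of one variable. The case $q\psi\equiv0$ follows from Lemmas \ref{Divide} and \ref{Extend}. It remains to show that if
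\begin{equation}\label{Good}
\psi(qx)-q\beta(x)\in\cL_1(X;\sigma)
\end{equation}
for $q$ in a dense set $B\subset[R]$, then $\psi\in\cL_1(RX;\sigma)$.

\emph{Step 1: (\ref{Good}) holds for all $|q|\leq R_0=R/K^C$.} It holds on $B-B$. For $1\leq\kappa\lesssim1$, the $q$ with $q,\kappa q\in B-B$ form a dense set. For these, $q(\beta(\kappa x)-\kappa\beta(x))\in\cL_1(X;\sigma)$. By the case already proved, $\beta(\kappa x)-\kappa\beta(x)\in\cL_1(X;\sigma/R)$. Given $|q|\leq R_0$, recurrence provides $\kappa\lesssim1$ with $\kappa q\in B-B$. Hence $\psi(q\kappa x)-q\beta(\kappa x)\in\cL_1(X;\sigma)$, and Lemma \ref{Extend} gives (\ref{Good}).

\emph{Step 2: the slopes.} Let $\alpha_q$ be the slope in (\ref{Good}). Take a prime $p\in[R_0/4,R_0/2]$, and subtract a linear function of $q$ so that $\alpha_p=0$. Since $\psi\in\cQ_1$, the function $(\alpha_{q+q'}-\alpha_q-\alpha_{q'})x$ is $\sigma$-tame. By Lemma \ref{Standard}(c), on $\ZZ/p\ZZ$ we have
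\[\alpha_{q+q'}-\alpha_q-\alpha_{q'}=\rho(q,q')+\epsilon(q,q'),\]
where $\rho$ is rational with denominator $\lesssim1$ and $\epsilon\lesssim\sigma/X$ is real. Such decompositions are unique, so $\epsilon$ satisfies the cocycle identity. Adding to $\alpha_q$ the average of $\epsilon(q,q')$ over $q'$ therefore removes $\epsilon$. Summing over $q'$ shows that the resulting function has values in $\QQ/\ZZ$. Its $p$-primary part is a homomorphism, which we subtract. Call what is left $\alpha'_q$.

The linearity test of \cite{BLR} says that a map between finite groups which fails to be additive on a proportion $\delta$ of pairs differs from a homomorphism on a proportion $O(\delta)$ of points. For a prime $\ell\ne p$, apply it to $\alpha'$ modulo the fractions whose denominators are not divisible by $\ell^i$. The target is an $\ell$-group, so the homomorphism is zero. Thus $\ell^i$ divides the denominator of $\alpha'$ at most $O(1)$ times as often as it divides that of $\rho$. Summing with weights $\log\ell$, the mean logarithm of the denominator of $\alpha'_q$ is $O(\log K)$. So for some $\alpha$ and half of all $q<p$, the function $\psi(qx)-q(\beta(x)+\alpha x)$ is $\sigma$-tame on $[X]$.

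\emph{Step 3: gluing.} For a dense set of triples $(q,x,x')$, the last function has the same value at $x$ and $x'$ up to $O(\sigma)$. Fix $x,x'$ and apply Lemma \ref{Extend} in the variable $q$. We find that $q\mapsto\psi(qy)$ lies in $\cL_1(R;\sigma)$ for a dense set of $y=x-x'\in[X]$, and hence also for differences of such $y$.

Choose $y_0=1$ and $y_{i+1}=m_iy_i$, with integers $m_i\leq\sqrt R$, ending at $y_J\asymp X/K^C$ with $J\ll1/\eta$. By recurrence there are $\kappa\lesssim1$ and real $\gamma_i$ such that each $\psi(\kappa qy_i)-\gamma_iq$ is $\sigma$-tame on $[R]$. Then $(\gamma_{i+1}-m_i\gamma_i)q$ is $\sigma$-tame on $[R/m_i]$. By Lemma \ref{Standard}(c), after replacing $\kappa$ by a multiple we have $\gamma_{i+1}-m_i\gamma_i\equiv\epsilon_i\pmod1$ with $\epsilon_i\lesssim\sigma m_i/R$. The number $\gamma=\gamma_0+\sum\epsilon_i/y_{i+1}$ satisfies $\|\gamma y_i-\gamma_i\|\lesssim\sigma/R$ for all $i$. Every $|x|\leq Ry_J$ is $\sum q_iy_i$ with $|q_i|\leq R$. So $\psi(\kappa x)-\gamma x$ is $\sigma$-tame in this range, and Lemma \ref{Extend} finishes the proof.
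\end{proof}

\begin{Lemma}\label{Algebra}
Let $\psi_1,\ldots,\psi_m\in\cQ_{k-1}$. Suppose that for a dense set of $w\in[R]^n$, and all choices of standard basis vectors $z_1,\ldots,z_k\in\ZZ^2$,
\begin{equation}\label{Relation}
\sum_j\iota_1(L_j(w,z_1))\cdots\iota_k(L_j(w,z_k))\psi_j\equiv0.
\end{equation}
Then $C\psi_1\equiv0$ for some positive integer $C\ll1$.
\end{Lemma}
\begin{proof}
Modulo $\cN_{k-1}$, the left side is a form of degree $D=kd$ in the operators $\iota_a(w_l)$. Differencing $D$ times shows that its polarization $E(w^{(1)},\ldots,w^{(D)})$ is $\equiv0$ on a dense set.

Say that a property holds for \emph{most} $q$ if it holds on $B-B$ for some dense $B\subset[R]$. This notion is closed under bounded intersections. For standard basis vectors $e_1,\ldots,e_D\in\ZZ^n$, we claim that $E(q_1e_1,\ldots,q_De_D)\equiv0$ for most $q_1$, for most $q_2$, and so on. Indeed, by induction the inner statement holds for a dense set of first arguments. By additivity it holds for their differences, and we restrict this dense set to a line in direction $e_1$. Consequently, for any fixed $J$ there is a dense set of $q\in[R]^J$ at which
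\begin{equation}\label{Polar}
E(q_{i_1}e_1,\ldots,q_{i_D}e_D)\equiv0
\end{equation}
for all $i_1<\cdots<i_D$ and all choices of basis vectors.

Regard (\ref{Polar}) as a linear system in the $\psi_j$ over the polynomial ring in symbols $Q_{a,i}=\iota_a(q_i)$. Split the indices into $kD+1$ blocks of size $k+2$. Let $S$ be the product, over the blocks $\{i_1,\ldots,i_k,i,i'\}$, of
\[Q_{1,i_1}\cdots Q_{k,i_k}(Q_{1,i}Q_{k,i'}-Q_{k,i}Q_{1,i'}).\]
We claim that at a complex point with $S\neq0$, the only solution $(\lambda_j)\in\CC^m$ is zero.

The point is a list of vectors $Q_i\in\CC^k$. Remove at most $k$ blocks which have the same span as all the blocks, and do this $D$ times in succession. The span $V$ of a remaining block lies in the span of each of the $D$ removed groups. By multilinearity,
\[\sum_j\lambda_j\prod_{a=1}^kL_j(W_a,z_a)=0\qquad\text{for all }W\in V\otimes\CC^n\text{ and }z_a\in\CC^2.\]
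Since $S\neq0$, there are $r,t\in V$ with $r_1\neq0$, $r_k=0$ and all $t_a\ne0$. Take $W_a=r_aw+\eps t_aw'$, and take $z_a=z$ or $z'$ according as $r_a\ne0$ or $r_a=0$. The lowest power of $\eps$ gives $\sum\lambda_jL_j(w,z)^aL_j(w',z')^b=0$ with $a,b\geq1$. Condition (ii) proves the claim.

By the Nullstellensatz, applied to the maximal minors, some $CS^M\psi_1$ is a combination of the left sides of (\ref{Polar}), with integer polynomial coefficients that we may take homogeneous. Thus $CS^M\psi_1\equiv0$ for a dense set of $q$. The factors of $S$ involve disjoint variables, and we remove them one at a time. If $\iota_a(q)^M\psi\equiv0$ for a dense set of $q$, then polarization gives $M!\,\iota_a(q_1)\cdots\iota_a(q_M)\psi\equiv0$ on a dense set, so $M!\psi\equiv0$ by Lemma \ref{Cancel}. For a binomial factor, polarize in $q_i$ with $q_{i'}$ fixed. The second case of Lemma \ref{Cancel} replaces the factor by $\iota_k(q_{i'})^M$, which is removed as before.
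\end{proof}

Call $w$ \emph{generic} if all $|\det(L_i,L_j)|\gtrsim R^{2d}$, and if the \emph{content} of each $L_j$, meaning the gcd of its coefficients, is $\lesssim1$. By Lemma \ref{Standard}, the constants can be chosen so that the other $w$ have density below any prescribed $K^{-A}$. In Lemmas \ref{Dual}--\ref{Ltwo} we assume that $\omega$ is supported on generic points. Then each $L_j$ takes each value $\lesssim U^2/N$ times on $[U]^2$.

Define the dual function $D_j$ by $\Lambda(f_1,\ldots,f_m)=\EE f_jD_j$. It is supported on $[N]$, and it is bounded if the other functions are. Lowering the degree of a dual function is a strategy of Peluse and Prendiville \cite{PP}, and substituting duals back into the form is called stashing in \cite{M2}.

\begin{Lemma}\label{Dual}
If the functions $f_i$ with $i\ne j$ are bounded and $\|D_j\|_2\gtrsim1$, then $\|D_j\|_\poly\gtrsim1$.
\end{Lemma}
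\begin{proof}
We may take $j=1$. Put $f_1=\overline{D_1}$. Lemma \ref{CS}, applied along the kernels of $L_2,\ldots,L_m$, verifies the hypothesis of Lemma \ref{Concat} with the polynomial $\prod_{i>1}\det(L_1,L_i)$. So $\|D_1\|_{U^s}\gtrsim1$. Now let $k\geq2$, and suppose that every dual function as in the statement has $\|e(P)D_j\|_{U^{k+1}}\gtrsim1$ for some $P$ of degree at most $s$. It suffices to deduce the same with $U^k$.

For $j=1,\ldots,m$ in turn, choose $g_j=e(P_j)D_j$ with large $U^{k+1}$ norm, and replace $f_j$ by
\[e(P_j(x))\,\EE_{h_0,\ldots,h_k}\prod_{\epsilon\in\{0,1\}^{k+1}\setminus0}\mathcal C^{|\epsilon|}g_j(x+\epsilon\cdot h).\]
We still have $|\Lambda|\gtrsim1$, and $g_1$ is a twist of the original $D_1$. Put $\Psi_w(z)=\sum P_j(L_j(w,z))$ and $g_0=e(\Psi_w)1_{[U]^2}$. In the $j$-th product, each factor other than $\overline{g_j}(L_jz+h_0)$ involves some $h_i$ with $i\geq1$. It is unchanged when $z$ is shifted by $t$ and $h_i$ by $-L_jt$. Apply Lemma \ref{CS} with these $k$ shifts, and take the Fourier transform in the last of them. For a dense set of $w$ and $t=(t_1,\ldots,t_{k-1})$ we obtain
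\[\int_{\TT^m}\Big|\widehat{\Delta_tg_0}\Big(\sum_j\xi_jL_j\Big)\Big|^2\prod_jN\big|\widehat{\Delta_{L_jt}g_j}(\xi_j)\big|^2\,d\xi\gtrsim1.\]
Here $L_j$ is identified with its vector of coefficients, and $L_jt=(L_jt_1,\ldots,L_jt_{k-1})$.

The factors in the product have bounded integrals. So we may restrict to the set where the first factor is $\gtrsim1$, which confines $\sum\xi_jL_j$ to $\lesssim1$ balls of radius $1/U$. Given the other variables, $\xi_j$ then lies in a set of measure $\lesssim1/N$. We may therefore assume that all the Fourier coefficients are $\gtrsim1$. Take $N'\asymp K^CN$ and round $\xi_j$ to a multiple of $1/N'$. For each $j$ and $h$ there are $\lesssim1$ such large frequencies of $\Delta_hg_j$, and we choose one, $\phi_j(h)$, at random. For some choice, $\sum\phi_j(L_jt)L_j$ is within $\tO(1/U)$ of a large frequency of $\Delta_tg_0$ for a dense set of $(w,t)$.

For the popular $w$ we have $\|g_0\|_{U^{k+1}}\gtrsim1$. By Lemma \ref{Standard}(b), the terms of $\Psi_w$ of degree above $k$ are major. Applying Lemma \ref{Standard}(b) again, now to $\Delta_tg_0$, and then the pigeonhole principle, we get on a dense set
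\begin{equation}\label{Frequency}
\sum_j\phi_j(L_jt)L_j=M_w(t)+\rho+\tO(1/U).
\end{equation}
Here $M_w$ is multilinear, coming from the terms of degree $k$, and $\rho$ is constant.

By Lemma \ref{BSG} we may shrink this set so that each $\phi_j$ agrees with some $\psi_j\in\cQ_{k-1}$. Restrict each $t_a$ to a suitable line in direction $z_a$, and evaluate (\ref{Frequency}) at $z_k$. Lemma \ref{Extend} then gives (\ref{Relation}). By Lemma \ref{Algebra}, $C\psi_1\in\cL_{k-1}(N,\ldots,N;1/N)$.

Call a function of $h\in[N]^{k-1}$ \emph{degenerate} if it has the form $\sum_i\beta_i(h)+\tO(1/N)$, with $\beta_i$ independent of $h_i$. We can repeat the last paragraph with each $h_i$ in the role of the first variable. Unwinding the definition of $\cL_{k-1}$ by the pigeonhole principle, we find a dense set on which, for every $i$,
\[\phi_1(h)=\alpha_i(h)h_i+\text{degenerate},\qquad\alpha_i\text{ independent of }h_i.\]

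Suppose that $\phi_1=h_1\cdots h_r\alpha(h_{r+1},\ldots,h_{k-1})+\text{degenerate}$ on a dense subset, where $r<k-1$. Take alternating sums over a dense family of boxes, with one fixed corner and with sides $a_i$. Degenerate terms cancel, leaving
\[a_1\cdots a_rA(a_{r+1},\ldots,a_{k-1})=a_{r+1}A'(a)+\tO(1/N),\]
where $A$ is the alternating sum of $\alpha$, and $A'$ is independent of $a_{r+1}$. Applying Lemma \ref{Divide} $r$ times shows that, on a dense subset, $A$ is affine in $a_{r+1}$ up to $\tO(N^{-r-1})$. So $\phi_1$ has the same shape with $r+1$ in place of $r$. In the end, $\phi_1=\gamma h_1\cdots h_{k-1}+\text{degenerate}$.

Multiplying $g_1$ by $e(\pm\gamma x^k/k!)$ cancels the first term. Call the product $g$. By the pigeonhole principle we may take the error $\tO(1/N)$ to be constant to any accuracy $K^{-C}/N$. Hence, for some bounded $b$,
\[\Big|\EE_{x,h}\,b(h)\Delta_hg(x)\prod_ie(-\beta_i(h)x)\Big|\gtrsim1.\]
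Every factor except the one at $x+h_1+\cdots+h_{k-1}$ omits one of the $k$ variables. Lemma \ref{CS} gives $\|g\|_{U^k}\gtrsim1$.
\end{proof}

\begin{Lemma}\label{Last}
Let $f_j=e(P_j)1_{[N]}$ for $j\geq2$, and let $\|f_1\|_2\lesssim1$. If $|\Lambda|\gtrsim1$, then $\|f_1\|_\poly\gtrsim1$.
\end{Lemma}
\begin{proof}
By Lemma \ref{Dual}, $\Lambda$ stays large when $f_1$ is replaced by some $e(P_1)1_{[N]}$. So $\Psi_w=\sum P_j(L_j)$ is major in $z$ for a dense set of $w$. Its coefficients are forms in $w$, so by Lemma \ref{Standard}(c) it is major for all $w\in[R]^n$.

Return to $f_1$ and fix a $w$ which contributes $\gtrsim1$. Split the range of $z$ into squares of side $\gtrsim U$ and classes of modulus $\lesssim1$, on almost all of which $e(\Psi_w)$ and the cutoffs are nearly constant. On one piece, $(f_1e(-P_1))(L_1z)$ has average $\gtrsim1$. The number of $z$ in this piece with $L_1z=x$ is, up to $O(1)$, a trapezoidal function on a progression of modulus $\lesssim1$. By partial summation, $f_1e(-P_1)$ has a large Fourier coefficient.
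\end{proof}

\begin{proof}[Proof of Theorem \ref{Inverse}]
Discard the non-generic $w$. Use Lemma \ref{Dual} to replace the functions other than $f_j$ by polynomial phases, one at a time. Then apply Lemma \ref{Last}.
\end{proof}

\begin{Lemma}\label{Ltwo}
There is $c_0>0$ with the following property. Suppose that $f_1,f_2$ have $L^2$ norms $\lesssim1$ and are at most $R^{c_0}$ in modulus, and that the other functions are bounded. If $|\Lambda|\gtrsim1$, then $\|f_1\|_\poly\gtrsim1$.
\end{Lemma}
\begin{proof}
Let $T_wf(x)=NU^{-2}\sum_{L_2z=x}f(L_1z)$, and let $T$ be the average of $\omega(w)T_w$, restricted to $[N]$. Let $E\subset[N]$ have density $\delta\geq1/R$. Then $T_w1_E$ is bounded, has mean $\lesssim\delta$, and has period $\det(L_1,L_2)$. So $\langle T_w1_E,T_{w'}1_E\rangle\lesssim\min(\delta,g\delta^2)$, where $g$ is the gcd of the two periods. Lemma \ref{Standard} gives $\|T1_E\|_q^q\lesssim\delta^{1+\theta}$ for $q\geq2$ and some $\theta>0$. Splitting into dyadic level sets, we see that if one function has $L^p$ norm $\lesssim1$, where $2\leq p\leq1/c_0$, and the rest are bounded, then the other duals have $L^{(1+\theta)p}$ norm $\lesssim1$. In particular $\|D_2\|_2\gtrsim1$ implies $\|D_2\|_1\gtrsim1$, so we may replace $f_2$ by a bounded function.

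We prove the lemma under the assumption $\|f_1\|_p\lesssim1$, by downward induction on $p\geq 2$. First let $p>C+2$, with $C$ as in Theorem \ref{Inverse}. Truncating $f_1$ at height $B=K^A$ changes it by $\lesssim B^{1-p}$ in $L^1$. For large $A$, the truncation has polynomial correlation at least $(BK^{O(1)})^{-C}$, which exceeds this error.

Suppose the result is known for $(1+\theta)p$. It then applies to $\overline{D_2}$ in the second slot, so we may replace $f_2$ by a polynomial phase without changing $f_1$. Do the same with $f_3,\ldots,f_m$, and apply Lemma \ref{Last}.
\end{proof}

We turn to the Segre cubic, using its classical description by singular matrices. Let $w=(V,w_1,w_2)\in\ZZ^{10}$, where $V$ is a $2\times3$ matrix and $w_1,w_2$ are row vectors. Let $M$ be the matrix with rows $a=w_1V$, $b=w_2V$ and $n=zV$. With indices modulo $3$, put
\[u_i=a_{i+1}b_{i+2}n_i,\qquad v_i=a_{i+2}b_{i+1}n_i,\qquad I(u)=(u_1+u_2+u_3,\ u_1u_2u_3).\]
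Since $\det M=0$, we have $I(u)=I(v)$. Put $x_i=I_1-2u_i$ and $y_i=I_1-2v_i$. Then $\sum x_i=I_1$ and $\sum x_i^3=I_1^3-24I_2$, so $(x,y)$ solves (\ref{Segre}). A general complex solution arises in this way. These six coordinates are our forms $L_j$, with $d=5$.

Call $w$ \emph{admissible at $p$} if $V$ has rank two modulo $p$ and there is no $i$ for which $p$ divides both $a_{i+1}b_{i+2}$ and $a_{i+2}b_{i+1}$. This has positive probability for each $p$, and fails with probability $O(p^{-2})$. Call $w$ \emph{admissible} if it is admissible at every $p$.

\begin{Lemma}\label{Moving}
The six forms are a moving system. For $q\leq R$, the proportion of $w\in[R]^{10}$ which are admissible and for which $q$ divides the content of a given $L_j$ is $\ll q^{-2+o(1)}$.
\end{Lemma}
\begin{proof}
By symmetry, consider $x_1$. If $p^r$ divides its content, then taking $n=a$ and $n=b$ gives
\[a_2a_3b_1+a_3a_1b_2-a_1a_2b_3\equiv a_3b_1b_2+a_1b_2b_3-a_2b_3b_1\equiv0\pmod{p^r}.\]
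Admissibility now forces all $a_i,b_i$ to be units. With $t_i=b_i/a_i$, we get $t_3\equiv t_1+t_2$ and $t_2^2+t_1t_2-t_1^2\equiv0$. In particular $a,b$ are independent modulo $p$, and so are $w_1,w_2$. Given such $w_1,w_2$, the pair $(a,b)$ is uniform, so the probability is $O(p^{-2r})$. This proves the estimate, and shows that the two coefficients have no common factor.

For $a=(1,1,1)$ and $b=(1,2,5)$, the line is spanned by $(-2,6,4;4,-2,6)$ and $(7,13,-3;13,-3,7)$. So no determinant vanishes identically. In the coordinates $(x,-y)$, the cubic contains every point $e_j-e_l$. Evaluating a relation as in (ii) at $e_j-e_l$ and $e_j-e_{l'}$ shows that its $j$-th coefficient is zero.
\end{proof}

In the positive octant, the level sets of $I$ are ovals around the diagonal, or points on it. Fix a small $\eps_0>0$ and a smooth function $0\leq\chi(u)\leq1$ which is constant on these level sets, is supported where $x\in(1/2,2)^3$, and equals $1$ where $x\in[1-\eps_0,1]^3$. Let $\mu_\infty$ be the probability measure proportional to $\chi(u)\,du$, and let $\mu_p$ be Haar measure on $\ZZ_p^3$. For $p\leq\infty$, let $\nu_p$ be the probability measure proportional to the Gelfand--Leray measure
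\[\delta(I(u)-I(v))\,d\mu_p(u)\,dv,\]
with $v$ in $\ZZ_p^3$ or in the positive octant. Under $\nu_p$, the points $u$ and $v$ are conditionally independent given $I$, and each has the conditional law of $\mu_p$. For finite $p$, let $\sigma_p$ be the density of $I$ under $\mu_p$. The normalizing constant of $\nu_p$ is then $Z_p=\int\sigma_p^2$.

\begin{Lemma}\label{Local}
Haar measure on $(w,z)\in\ZZ_p^{12}$, conditioned on admissibility at $p$, pushes forward to $\nu_p$. Moreover $Z_p\leq1+O(1/p)$, and $\sigma_p\gg1$ almost everywhere on the image of $I$. There is a smooth $0\leq\omega_0\leq1$, compactly supported where $V$ has rank two and all $a_i,b_i>0$, such that $\omega_0(w)\chi(u)\,dw\,dz$ pushes forward to a positive multiple of $\nu_\infty$.
\end{Lemma}
\begin{proof}
If $V$ is uniform of rank two modulo $p$, then the rows of $M$ are independent and uniform in a uniformly random primitive plane. By the linear Blaschke--Petkantschin formula, $(a,b)$ then has density proportional to $|a\times b|_p^{-1}$. So $M$ has law $Y_p^{-1}\delta(\det M)\,dM$, where $Y_p=\int|a\times b|_p^{-1}=1+O(1/p)$.

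Now consider the monomial map $M\mapsto(u,v)$ on all matrices. It maps matrices of units onto the pairs of unit vectors with equal products. Under the coprimality condition, it is a bijection from valuations of $M$ to pairs of valuation vectors with equal sums. Indeed $n_i$ must have the smaller of the valuations of $u_i$ and $v_i$, and the rest is then forced. So it sends $dM$ to $(1-1/p)^4\delta(u_1u_2u_3-v_1v_2v_3)\,du\,dv$. Since $\det M=\sum u_i-\sum v_i$, we obtain $\nu_p$, and $Z_p\leq(1-1/p)^{-4}Y_p$.

Over $\RR$, take $\omega_0=\omega_1(V)\omega_2(a,b)$, with $\omega_1$ invariant under rotations of $\RR^3$. The same computation gives $\nu_\infty$ times a function of the ratios $u_i/v_i$, namely the integral of $\omega_2$ against multiplicative Haar measure on the corresponding fibre. Choose $\omega_2$ to make this constant when all the ratios lie in $[1/4,4]$.

Modulo $p$, each fibre of $I$ is an absolutely irreducible cubic or a union of three lines. For large $p$ it has at least $p/2$ smooth points, so $\sigma_p\geq1/2$. For any $p$, the flow of $\nabla I_1\times\nabla I_2$ from a smooth point is defined and injective for times $t\in p^2\ZZ_p$. The measure on the fibre is $dt$, so $\sigma_p\geq p^{-2}$.
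\end{proof}

Let $\omega(w)=\omega_0(w/R)$ for admissible $w$, and let it be zero otherwise. Let $\bE$ denote the average over integer points $(w,z)$ with weight $\omega(w)\chi(u/N)$. The total weight is $\asymp R^{10}U^2=N^2$. Let $\cM$ denote the average over all $u\in\ZZ^3$ with weight $\chi(u/N)$. A \emph{phase sum} is a function
\[F(u)=\sum_tc_te(P_t(u)),\qquad\sum_t|c_t|\lesssim1,\qquad P_t(u)=\sum_{i=1}^3P_{t,i}(x_i),\quad\deg P_{t,i}\leq s.\]

\begin{Lemma}\label{Approx}
Let $f:\ZZ\to[0,1]$ and $F_0(u)=f(x_1)f(x_2)f(x_3)$. There is a phase sum $F$ with
\[\bE F(u)\overline{F(v)}=\bE F_0(u)F_0(v)+O(K^{-10}),\qquad\cM F=\cM F_0+O(K^{-10}).\]
\end{Lemma}
\begin{proof}
We may work on $(N/2,2N)$. Given $\eps>0$, repeatedly subtract from $f$ the projection onto a polynomial phase which correlates with the remainder by more than $\eps$. We obtain $f=f^\sharp+f^\flat$, where $f^\sharp$ is a combination of phases with total coefficient mass $O(1/\eps)$, both parts have $L^2$ norm $O(1)$, and $\|f^\flat\|_\poly\leq\eps$. For $i=1,2,3$ in turn, replace $f(x_i)f(y_i)$ by $f^\sharp(x_i)\overline{f^\sharp(y_i)}$, taking $\eps=K^{-A_i}$ with $A_i$ large in terms of the earlier choices. Each error term has two functions bounded in $L^2$, one of which is $f^\flat$ or its conjugate. The other four are bounded independently of $A_i$. After expanding $\chi$ in a Fourier series, Lemma \ref{Ltwo} shows that the generic $w$ contribute $O(K^{-10})$.

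We must also treat the other $w$, with a bound independent of $A_i$. Those with some content above $\sqrt R$ are negligible, by Lemma \ref{Standard}. If $L_j$ has content $q$, it takes a given value $x\in(N/2,2N)$ at most $O(qU^2/N)$ times, and only when $q\mid x$. By Lemma \ref{Moving} and the divisor bound, a set of remaining $w$ of density $\delta$ therefore gives this value mass at most $N^{o(1)-1}(\delta T+1/T)$, for any $T\geq1$. Take $T=\delta^{-1/2}$ and use Cauchy--Schwarz on the two $L^2$ functions. The resulting factor $N^{o(1)}\delta^{1/2}$ suffices.

In $\cM$, the point $x$ runs over all triples of equal parity. Expand this condition and $\chi$ into linear phases. The sum then factorizes, and the second estimate follows.
\end{proof}

Embed $u\in\ZZ^3$ in $\mathbb G=\RR^3\times\prod_p\ZZ_p^3$, with real component $u/N$. Put $\mu=\prod\mu_p$ and $\nu=\prod\nu_p$. If $P(u)$ is major on $[N]^3$, then $e(P)$ extends to a function $\psi=\prod_{p\leq\infty}\psi_p$ on $\mathbb G$, whose finite part has period $q\lesssim1$.

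Call a bounded function on $\mathbb G^2$ \emph{simple} if it is a function of period $\lesssim1$ times a function of the real components with Lipschitz constant $\lesssim1$. Call it \emph{regular} if, for each fixed $A$, it is within $K^{-A}$ of a sum of $\lesssim1$ simple functions, in $L^1$ for both $\bE$ and $\nu$. Products of regular functions are regular. We write $\approx$ for equality up to $O(K^{-A})$ for any prescribed $A$.

\begin{Lemma}\label{Regular}
Let $\varphi$ be regular. Then $\bE\varphi\approx\int\varphi\,d\nu$. If $|\bE\varphi e(P)|\gtrsim1$ for a polynomial $P(w,z)$ of bounded degree, then $P$ is major on $[R]^{10}\times[U]^2$. For $\psi$ as above and $q\lesssim1$, the conditional expectation $\mu(\psi\mid I)$ and the function $\prod_{p\mid q}\sigma_p(I)^{-1}$ are regular.
\end{Lemma}
\begin{proof}
Detect admissibility by M\"obius inversion. By Lemma \ref{Standard}(a) and the divisor bound, moduli above $T$ contribute at most $N^{o(1)}T^{-\theta}$. We may thus assume that $\varphi$ and the weight are simple. The first two assertions follow on splitting into residue classes and small boxes, and using Lemma \ref{Standard}(b).

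At the real place, conditional expectation is the average over one period of the flow of $\nabla I_1\times\nabla I_2$. By the Morse lemma, this period $\tau(u)$ is smooth and positive, even on the diagonal. So the real factor is Lipschitz, with constant $\lesssim1$.

The polynomial $I_2(I_1^3-27I_2)$ vanishes at the critical points of $I$. Hence some non-zero integer multiple $D(I)$ of a power of it lies in the ideal of $\ZZ[u]$ generated by the $2\times2$ minors of the Jacobian of $I$. Suppose $p^r\,\|\,D(I_0)$. At every point above $I_0+p^{r+1}\ZZ_p^2$, some minor has valuation at most $r$. By Hensel's lemma, the image of Haar measure on any class modulo $p^j$ then has constant density on $I_0+p^{j+2r+1}\ZZ_p^2$. So on the set where $\gcd(D(I),q^\infty)=g$, the finite parts of both functions have period $q^2g^2$. If $g>T$, then $D(I)$ is divisible by one of the $N^{o(1)}$ integers in $(T,qT]$ composed of primes dividing $q$. This has probability at most $N^{o(1)}T^{-\theta}$ for both measures, by Lemmas \ref{Standard} and \ref{Local}.
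\end{proof}

The last lemma recovers a Cauchy--Schwarz inequality, although the trivial solutions carry almost no weight.

\begin{Lemma}\label{Positive}
For every phase sum $F$,
\[|\cM F|^2\ll(\log N)^{O(1)}\big(|\bE F(u)\overline{F(v)}|+K^{-10}\big).\]
\end{Lemma}
\begin{proof}
The only linear relations among the $j$-th powers of the six coordinates, for $j\geq1$, are those in (\ref{Segre}). Indeed, the points $e_i-e_l$ show that there is none for even $j$, and that for odd $j$ the only candidate is $\sum x_i^j=\sum y_i^j$. The solution $(1,5,5;2,3,6)$ excludes $j\geq5$.

Take $A$ large in terms of the bound for $\sum|c_t|$. By Lemmas \ref{Regular} and \ref{Standard}(b), the averages $\bE e(P_t(u)-P_{t'}(v))$, $\bE e(P_{t'}(u)-P_t(v))$ and $\cM e(P_t)$ are all $O(K^{-A})$ unless
\[P_t=\gamma_t+\text{major},\qquad\gamma_t=\alpha_t\sum x_i^3+\beta_t\sum x_i.\]
So we may discard all other $t$. Write $e(P_t)=e(\gamma_t)\psi_t$, and put
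\[g_t=\mu(\psi_t\mid I),\qquad G=\sum_tc_te(\gamma_t)g_t.\]

Each $\gamma_t$ is a function of $I$. The function $\varphi=\psi_t(u)\overline{\psi_{t'}(v)}-g_t\overline{g_{t'}}$ is regular, and its conditional mean given $I$ is zero under $\nu$. Hence $\bE\varphi e(\gamma_t-\gamma_{t'})\approx0$. Indeed, otherwise $\gamma_t-\gamma_{t'}$ is major, and then the whole integrand is regular with integral zero. Therefore
\begin{equation}\label{Square}
\bE F(u)\overline{F(v)}=\bE|G|^2+O(K^{-10}).
\end{equation}

We test $G$ against a weight modelled on Selberg's sieve. Put $\theta_p=Z_p/\sigma_p(I)-1$. Then $(1+\theta_p)\nu_p$ has first marginal $\mu_p$, and by Lemma \ref{Local},
\[\int\theta_p\,d\nu_p=0,\qquad\int\theta_p^2\,d\nu_p\leq Z_p-1\ll1/p.\]
Similarly, $W_\infty\nu_\infty$ has first marginal $\mu_\infty$, where $W_\infty$ is a suitable constant multiple of $1/\tau(u)$. Set
\[W=W_\infty\sum_{\substack{r\leq K^{3A}\\ r\text{ square-free}}}\ \prod_{p\mid r}\theta_p.\]
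This is a regular function of $I$. Its terms are orthogonal under $\nu$, so $\bE W^2\ll(\log N)^{O(1)}$.

We claim that $\bE e(\gamma_t)g_tW=\cM e(P_t)+O(K^{-A})$. Both sides are $O(K^{-A})$ unless $\gamma_t$ is major. In that case $e(P_t)$ extends to some $\psi$ of period $q\lesssim1$, and the two sides are $\approx\int\psi W\,d\nu$ and $\approx\int\psi\,d\mu$. In the first integral only $r\mid q$ contribute, and the sum over all square-free $r\mid q$ is exactly $\int\psi\,d\mu$. There are $N^{o(1)}$ omitted terms, and each is $\ll r^{-1/2+o(1)}$ with $r>K^{3A}$. This proves the claim.

Thus $\bE GW=\cM F+O(K^{-10})$, and the lemma follows from Cauchy--Schwarz and (\ref{Square}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
At the cost of a factor $O(\log N)$ in $|A|$, and after decreasing $N$ and adjusting $c$, we may assume that $A\subset[(1-\eps_0)N,N]$ and that its elements have the same parity. Let $\delta=|A|/N\geq1/K$ and $f=1_A$. Then $\cM F_0\gg\delta^3$, so Lemmas \ref{Approx} and \ref{Positive} give
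\[\bE\prod_{i=1}^31_A(x_i)1_A(y_i)\gg\delta^6(\log N)^{-O(1)}.\]
Hence at least $\delta^6N^{2-o(1)}$ admissible points $(w,z)$ yield solutions in $A$. The trivial solutions lie on a proper subvariety, and account for only $O(N^2/R)$ of these points.

Finally, fix a non-trivial solution. The entries of $M$ divide $u_1u_2u_3\neq0$, so there are $N^{o(1)}$ choices for $M$, and $M$ has rank two. The rows of $V$ are a basis of the integer lattice in the row space of $M$. They have length $O(R)$ and span an area $\gg R^2$, which leaves $O(1)$ choices for $V$. Together $M$ and $V$ determine $(w,z)$. So there are at least $\delta^6N^{2-o(1)}=|A|^6N^{-4-o(1)}$ distinct non-trivial solutions.
\end{proof}

\end{document}
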